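\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{observation}[equation]{Observation}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{proofoverview}{Proof Overview}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
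\newcommand{\Hup}{\mathrm{H}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\hpr}[1]{h^{#1}_{\mathrm{pr}}}
\newcommand{\Kpi}{\mathrm{K}(\pi,1)}

\title{\Large The Hopf \& Singer conjectures in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the étale analogues of the Hopf and Singer conjectures for smooth projective varieties in every characteristic.
Namely, if $X$ is an étale $\Kpi$ of dimension $d$, then $(-1)^d\chi(X)\geq 0$, and outside of degree $d$ the $\ell$-adic Betti numbers of the finite étale covers of $X$ grow sublinearly in the degree of the cover.
The same is true for every smooth variety that is finite over a projective étale $\Kpi$.
The proof has two parts.
First, we deduce from the hard Lefschetz theorem that each ample class on the blow-up of the diagonal bounds the Betti numbers below the middle degree.
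Second, we show that in the tower of covers of a $\Kpi$, these blow-ups carry ample classes that are arbitrarily small on one factor and bounded on the other.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Let $M$ be a closed aspherical manifold of dimension $2d$.
The \emph{Hopf conjecture} predicts that $(-1)^d\chi(M)\geq 0$.
The stronger \emph{Singer conjecture} predicts that the $L^2$-Betti numbers of $M$ vanish outside of degree $d$; see \cite[Chapter 11]{LuckBook}.
If $\pi_1(M)$ is residually finite, Lück's approximation theorem \cite{Luck} turns this into a statement about finite covers: outside of degree $d$, their Betti numbers grow sublinearly in the number of sheets.

In this form, both conjectures make sense for the étale homotopy type of a smooth projective variety over any algebraically closed field.
The purpose of this paper is to prove them there.
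Our interest is in positive characteristic, where there is neither a universal cover on which to do analysis nor a discrete group to which one could apply the theory of $L^2$-invariants.

\subsection{Betti numbers of aspherical varieties}

Fix an algebraically closed field $k$ and a prime $\ell$ invertible in $k$.
For a $k$-variety $Y$, write $h^i(Y)$ for the dimension of $\Hup^i_{\text{ét}}(Y;\QQ_\ell)$, and $\chi(Y)$ for the alternating sum of these numbers.
A variety is an \emph{étale $\Kpi$} if its profinite étale homotopy type is the classifying space of its étale fundamental group.

\begin{theorem}[Hopf and Singer conjectures; Corollary \ref{cor:aspherical}]\label{intro:main}
Let $X$ be a smooth projective $k$-variety of dimension $d$.
Assume that $X$ is an étale $\Kpi$ or, more generally, that $X$ admits a finite morphism to a (possibly singular) projective étale $\Kpi$.
Then $(-1)^d\chi(X)\geq 0$, and
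\begin{equation*}
	\lim_{Y\to X}\frac{h^i(Y)}{\deg(Y/X)}=
	\begin{cases}
		(-1)^d\chi(X), & i=d\\
		0, & i\neq d.
	\end{cases}
\end{equation*}
The limit is over all connected finite étale covers of $X$, ordered by domination.
\end{theorem}

All that we use is that some ample line bundle on $X$ acquires roots of unbounded order, invertible in $k$, on finite étale covers (Theorem \ref{thm:main}).
This is often easy to check.
For example, it holds for every smooth subvariety of an abelian scheme over a projective curve of positive genus.

Over $\CC$, these questions have a long history.
The Singer conjecture was proven for Kähler hyperbolic manifolds by Gromov \cite{Gromov}, and for nonpositively curved Kähler manifolds by Jost--Zuo \cite{JostZuo} and Cao--Xavier \cite{CaoXavier}.
Di Cerbo--Lombardi \cite{DL} treated varieties with semismall Albanese map and residually finite fundamental group.
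Following work of Liu--Maxim--Wang \cite{LMW} and Arapura--Wang \cite{AW}, Deng--Wang \cite{DW} proved the Hopf conjecture for projective manifolds with linear fundamental group.
Very recently, Choi \cite{Choi} proved the Singer conjecture when the fundamental group virtually embeds in a right-angled Artin group.

These results do not apply to varieties that fail to lift to characteristic $0$.
In characteristic $p$, we are aware of three earlier sources for the sign of $\chi(X)$: positivity of Chern classes, when $\Omega_X^1$ is nef \cite{FL}; the geography of surfaces \cite{SB}; and generic vanishing, when $X$ is finite over an abelian variety \cite{Weissauer,BSS,EK}.
Theorem \ref{intro:main} makes no assumption on the cotangent bundle, the dimension, or the Albanese variety.

\subsection{Betti numbers and the blow-up of the diagonal}

We deduce Theorem \ref{intro:main} from an inequality that has nothing to do with fundamental groups.
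Let $Y$ be a smooth projective variety of dimension $d\geq 2$, and let $L$ be the class of a smooth ample divisor.
Write $\hpr{j}(Y)=h^j(Y)-h^{j-2}(Y)$ for $j\leq d$, and set
\begin{equation}\label{eq:chern}
	\mathrm{C}_Y(u)=\sum_{r=0}^{d-1}u^r\int_Y L^{r+1}c_{d-1-r}(\Omega^1_Y).
\end{equation}
On the blow-up $\Bl_\Delta(Y\times Y)$ of the diagonal, write $L_1$ and $L_2$ for the two pullbacks of $L$, and $E$ for the exceptional divisor.

\begin{theorem}[diagonal inequality; Corollary \ref{cor:bound}]\label{intro:bound}
Let $a>0$ and $b\geq 4a$ be rational numbers such that $aL_1+bL_2-E$ is ample.
Then for $0\leq j<d$ we have
\begin{equation*}
	\hpr{j}(Y)<2a\,(a/b)^{d-j-1}\,\mathrm{C}_Y(a+b).
\end{equation*}
\end{theorem}

Over $\CC$, one would look for such an inequality among the Hodge--Riemann relations.
In characteristic $p$, we work with Deligne's hard Lefschetz theorem instead.
It says that certain forms are nondegenerate, but gives no information about their signs.
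A familiar way to recover signs, used by McMullen \cite{McMullen} and de Cataldo--Migliorini \cite{dCM}, is to move the ample class to a region where the sign is evident.
The difficulty here is that Deligne's theorem only concerns \emph{rational} ample classes, so the sign could change at an irrational point of the path.

\begin{proofoverview}
Let $B\subset Y$ be a smooth divisor of class $L$, and blow up $Y\times B$ along the graph of the inclusion.
Hard Lefschetz on this blow-up implies that an explicit rational function $\Phi(a,b)$, whose coefficients are Betti and Chern numbers of $Y$, has no rational zero in the ample range.
We exclude irrational zeros by introducing one more parameter.
Blowing up points of $B$ with small weights $\varepsilon_i$ subtracts from $\Phi$ a positive multiple of $\sum_i\varepsilon_i^{d-1}$.
By the Hilbert--Waring theorem, this sum can be any small positive rational number.
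Thus a real zero of $\Phi$ would produce a rational ample class, on another variety, for which hard Lefschetz fails.
It follows that $\Phi>0$, and this gives Theorem \ref{intro:bound}.

The polynomial $\mathrm{C}_Y$ is proportional to the degree of the cover $Y\to X$.
So to prove Theorem \ref{intro:main}, we need to let $a$ tend to $0$ while keeping $b$ bounded.
The obstructions are pairs of maps $f,g$ from a curve to $Y$ that agree at many points.
By a noetherianity argument, once $Y$ is large enough, any such pair induces conjugate homomorphisms to $\pi_1^{\text{ét}}(X)$.
If $X$ is aspherical, this forces $f$ and $g$ to have the same degree, and then they impose no condition on $a$.
\end{proofoverview}

\subsection*{Linear overview}

Section \ref{sec:background} fixes conventions and isolates the consequence of asphericity that we need.
In \S\ref{sec:inequality} we prove the diagonal inequality, and in \S\ref{sec:ample} we construct the ample classes.
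These two sections can be read in either order.
Section \ref{sec:application} combines them.

\section{Background}\label{sec:background}

After setting up notation (\S\ref{subsec:notation}), we review the Lefschetz theorems (\S\ref{subsec:lefschetz}) and discuss line bundles on aspherical varieties (\S\ref{subsec:aspherical}).

\subsection{Conventions}\label{subsec:notation}

\begin{notation}
A \emph{variety} is an integral separated $k$-scheme of finite type.
A \emph{curve} is a smooth projective variety of dimension $1$.
A \emph{cover} is a finite étale morphism with nonempty connected source.
We fix an isomorphism $\QQ_\ell(1)\cong\QQ_\ell$ and write $\Hup^*(V)$ for $\Hup^*_{\text{ét}}(V;\QQ_\ell)$.
We use the same letter for a line bundle or $\QQ$-divisor, its cohomology class, and its pullback to a cover.
\end{notation}

\begin{recollection}[ample classes {\cite{Kleiman}}]\label{rec:ample}
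For $\QQ$-divisors on a projective variety, ampleness is an open condition, and the sum of an ample class and a nef class is ample.

We also use the following consequence.
Let $h\colon V'\to V$ be a morphism of projective varieties, let $A$ be ample on $V$, and let $D$ be nef and $h$-ample on $V'$.
Then $h^*A+D$ is ample.
Indeed, $h^*A+\tau D$ is ample for small $\tau>0$, and $(1-\tau)D$ is nef.
\end{recollection}

\subsection{The Lefschetz theorems}\label{subsec:lefschetz}

\begin{recollection}\label{rec:lefschetz}
Let $V$ be a smooth projective variety of dimension $n$.
\begin{enumerate}
	\item \emph{Hard Lefschetz} \cite[Théorème 4.1.1]{Deligne}: for every ample $\QQ$-divisor $A$ and $r\geq 0$, multiplication by $A^r$ is an isomorphism $\Hup^{n-r}(V)\to\Hup^{n+r}(V)$.
	\item \emph{Weak Lefschetz} \cite[Chapter VI, \S7]{Milne}: if $B\subset V$ is a smooth ample divisor and $r\geq n$, then the Gysin map $\Hup^r(B)\to\Hup^{r+2}(V)$ is an isomorphism.
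\end{enumerate}
\end{recollection}

\begin{observation}[the class of the diagonal]\label{obs:diagonal}
Let $Y$ be a smooth projective variety of dimension $d$ with an ample class $L$.
For $0\leq j\leq d$, let $P^j\subset\Hup^j(Y)$ be the kernel of $L^{d-j+1}$.
By hard Lefschetz, $P^j$ has dimension $\hpr{j}(Y)$, and $\Hup^*(Y)$ is the direct sum of the spaces $L^rP^j$ for $0\leq r\leq d-j$.
Under the Poincaré pairing, $L^rP^j$ is dual to $L^{d-j-r}P^j$ and orthogonal to the other summands.
Choose bases $(u_s)$ and $(u'_s)$ of $P^j$ with $\int_Y L^{d-j}u_su'_t=\delta_{st}$, and set
\begin{equation*}
	\kappa_j=(-1)^j\sum_s u_s\otimes u'_s\in\Hup^{2j}(Y\times Y).
\end{equation*}
The class of the diagonal is $\sum_v(-1)^{\deg v}\,v\otimes v^\vee$, where $v$ runs over a homogeneous basis of $\Hup^*(Y)$ and $v^\vee$ over the dual basis.
Hence
\begin{equation}\label{eq:diagonal}
	[\Delta]=\sum_{j=0}^d\sum_{r=0}^{d-j}L_1^{d-j-r}L_2^r\,\kappa_j
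	\qquad\text{and}\qquad
	\int_Y L^{d-j}\Delta^*\kappa_j=(-1)^j\hpr{j}(Y).
\end{equation}
The same formula gives $\chi(Y)=\int_Y\Delta^*[\Delta]=\int_Y c_d(T_Y)$.
In particular, $\chi$ is multiplicative in covers.
\end{observation}

\subsection{Virtually divisible line bundles}\label{subsec:aspherical}

\begin{recollection}[{\cite[\S4]{Achinger}}]\label{rec:kpi1}
A variety $T$ is an étale $\Kpi$ if and only if for every locally constant sheaf $\Fcal$ of finite abelian groups and every $i>0$, each class in $\Hup^i_{\text{ét}}(T;\Fcal)$ vanishes on some cover of $T$.
\end{recollection}

\begin{definition}
A line bundle $L$ on a variety $T$ is \emph{virtually divisible} if, for infinitely many integers $n>0$ invertible in $k$, there is a cover of $T$ on which $L$ has an $n$-th root.
\end{definition}

\begin{example}\label{ex:divisible}
Each of the following carries a virtually divisible ample line bundle.
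\begin{enumerate}
	\item \emph{A projective étale $\Kpi$.}
	By the Kummer sequence, the obstruction to an $n$-th root is a class in $\Hup^2_{\text{ét}}(T;\mu_n)$.
	It vanishes on a cover by Recollection \ref{rec:kpi1}.

	\item \emph{A variety finite over a projective variety that carries one.}
	Finite pullback preserves both properties.

	\item \emph{A projective abelian scheme $A\to T$, where $T$ is a projective variety that carries one.}
	Call the given line bundle $L$.
	Let $\Theta$ be a symmetric, relatively ample line bundle on $A$ that is trivial along the zero section.
	Then $\Theta\otimes L^{c}$ is ample for $c\gg 0$, and $[n]^*\Theta\cong\Theta^{n^2}$.
	If $L$ has an $n$-th root on $T'\to T$, then $\Theta\otimes L^c$ has one on the cover $A_{T'}\to A$ given by the projection followed by $[n]$.
\end{enumerate}
\end{example}

\begin{definition}
Let $C$ be a curve and $X$ a variety.
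We call two morphisms $f,g\colon C\to X$ \emph{homotopic} if for every Galois cover $Y\to X$, with group $G$, the $G$-torsors $f^*Y$ and $g^*Y$ over $C$ are isomorphic.
\end{definition}

\begin{lemma}\label{lem:degree}
Let $L$ be a virtually divisible line bundle on $X$.
If $f,g\colon C\to X$ are homotopic, then $\deg f^*L=\deg g^*L$.
\end{lemma}

\begin{proof}
Let $n$ be invertible in $k$ and such that $L$ has an $n$-th root on a cover.
Write $\widetilde X$ for the universal profinite étale cover of $X$.
Since $\Hup^1_{\text{ét}}(\widetilde X;\mu_n)=0$, the Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation*}
	\Hup^2(\pi_1^{\text{ét}}(X);\mu_n)\to\Hup^2_{\text{ét}}(X;\mu_n)\to\Hup^2_{\text{ét}}(\widetilde X;\mu_n).
\end{equation*}
The class of $L$ vanishes on $\widetilde X$.
Hence it comes from a class $u\in\Hup^2(G;\mu_n)$, where $G$ is the group of a Galois cover $Y\to X$.
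The class of $f^*L$ in $\Hup^2_{\text{ét}}(C;\mu_n)\cong\ZZ/n$ is the pullback of $u$ along the classifying map of $f^*Y$, and likewise for $g$.
So the two degrees are congruent modulo $n$.
As this holds for infinitely many $n$, they are equal.
\end{proof}

\section{From hard Lefschetz to the diagonal inequality}\label{sec:inequality}

In this section we prove Theorem \ref{intro:bound}, in the more precise form of Theorem \ref{thm:inequality}.
In \S\ref{subsec:nonvanishing} we show that hard Lefschetz on a blow-up prevents two numbers from being equal.
We compute these numbers for the graph of a blown-up ample divisor in \S\ref{subsec:graph}, and determine which of them is larger in \S\ref{subsec:sign}.

\subsection{Hard Lefschetz on a blow-up}\label{subsec:nonvanishing}

\begin{lemma}\label{lem:nonvanishing}
Let $e\geq 1$, let $W$ be a smooth projective variety of dimension $2e+1$, and let $Z\subset W$ be a smooth closed subvariety of dimension $e$ with normal bundle $N$.
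Write $\pi\colon\widetilde W\to W$ for the blow-up of $Z$ and $E$ for its exceptional divisor.
Let $t$ be a $\QQ$-divisor on $W$ such that $\pi^*t-E$ is ample, and let $\alpha\in\Hup^{2e}(W)$ satisfy $t\alpha=[Z]$.
Then
\begin{equation*}
	\int_Z\alpha\neq\int_Z\sum_{r=0}^e(-t)^rc_{e-r}(N).
\end{equation*}
\end{lemma}

\begin{proof}
Write $j\colon E\to\widetilde W$ for the inclusion, $q\colon E\to Z$ for the projection, and $\xi=-j^*E$.
Consider the polynomial $P(T)=\sum_{r=0}^e T^rc_{e-r}(N)$.
The key formula for blow-ups \cite[Proposition 6.7(a)]{Fulton} says that
\begin{equation*}
	\pi^*[Z]=j_*c_e\bigl(q^*N/\Ocal_E(-1)\bigr)=j_*P(\xi).
\end{equation*}
Polynomial division provides a class $\gamma\in\Hup^{2e-2}(E)$ with
\begin{equation*}
	P(\xi)=(\xi+q^*t)\gamma+q^*P(-t).
\end{equation*}
By the projection formula,
\begin{align*}
	(\pi^*t-E)\cdot j_*\gamma&=\pi^*[Z]-j_*q^*P(-t),\\
	(\pi^*t-E)\cdot\pi^*\alpha&=\pi^*[Z]-j_*q^*(\alpha|_Z).
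\end{align*}

Suppose that the two integrals in the statement agree.
Since $\Hup^{2e}(Z)$ is one-dimensional, this means that $\alpha|_Z=P(-t)$.
So $\pi^*t-E$ annihilates the class $\pi^*\alpha-j_*\gamma\in\Hup^{2e}(\widetilde W)$.
By hard Lefschetz, $\pi^*\alpha=j_*\gamma$.
The morphism $q$ has relative dimension $e$, so $q_*\gamma$ has degree $-2$ and vanishes.
Therefore $\alpha=\pi_*j_*\gamma=0$, and so $[Z]=0$.
This is impossible, because $Z$ has positive degree with respect to an ample class.
\end{proof}

\subsection{The graph of a blown-up divisor}\label{subsec:graph}

For the rest of this section, $Y$ is a smooth projective variety of dimension $d\geq 2$, and $B\subset Y$ is a smooth ample divisor with class $L$.
Note that $B$ is connected.
We put $e=d-1$.

\begin{notation}
For $m\geq 1$ and $a,b>0$, set
\begin{equation*}
	\Gamma_m(a,b)=\sum_{s=0}^{m-1}(-1)^{m-1-s}(m-s)\frac{b^s}{a^{s+1}}
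	=\frac{b^{m-1}}{a^m}\sum_{r=0}^{m-1}(r+1)\Bigl(-\frac ab\Bigr)^r.
\end{equation*}
With $\mathrm{C}_Y$ as in \eqref{eq:chern}, set
\begin{equation*}
	\Phi(a,b)=\mathrm{C}_Y(a+b)-\sum_{j=0}^{d-1}\hpr{j}(Y)\,\Gamma_{d-j}(a,b).
\end{equation*}
This is a rational function with rational coefficients.
\end{notation}

\begin{notation}\label{ntn:graph}
Let $a,b,\varepsilon_1,\ldots,\varepsilon_n$ be positive rational numbers.
Let $B'$ be the blow-up of $B$ at $n$ distinct closed points, with exceptional divisors $F_1,\ldots,F_n$.
(If $e=1$, then $B'=B$ and the $F_i$ are the chosen points.)
Write $\beta\colon B'\to Y$ for the natural morphism, and set
\begin{equation*}
	\eta=\sum_i\varepsilon_iF_i,\qquad M=b\,\beta^*L-\eta,\qquad\sigma=\sum_i\varepsilon_i^e.
\end{equation*}
Let $W=Y\times B'$, and let $Z\cong B'$ be the graph of $\beta$ in $W$.
Write $x$ and $y$ for the pullbacks to $W$ of the classes $L$ on $Y$ and $\beta^*L$ on $B'$, respectively, and set $t=ax+M$.
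\end{notation}

Since $\beta$ maps each $F_i$ to a point, and $\int_{B'}F_i^e=(-1)^{e-1}$, we have
\begin{equation}\label{eq:eta}
	\eta\cdot\beta^*u=0\quad\text{for all }u\in\Hup^{>0}(Y),
	\qquad\text{and}\qquad
	\int_{B'}(-\eta)^e=-\sigma.
\end{equation}

\begin{proposition}\label{prop:forbidden}
Keep Notation \ref{ntn:graph}, and write $v=\int_YL^d$.
If $\pi^*t-E$ is ample on $\Bl_Z(W)$, then
\begin{equation*}
	\Phi(a,b)\neq\sigma\Bigl(1-\frac{1}{a^dv}\Bigr).
\end{equation*}
\end{proposition}

\begin{proof}
We solve the equation $t\alpha=[Z]$ and evaluate both sides of Lemma \ref{lem:nonvanishing}.
We continue to write $\kappa_j$ for the pullback of $\kappa_j$ along $\mathrm{id}\times\beta\colon W\to Y\times Y$, and abbreviate $m=d-j$.
The subvariety $Z$ is the transverse preimage of the diagonal, so \eqref{eq:diagonal} gives
\begin{equation*}
	[Z]=\sum_{j=0}^d\sum_{r=0}^{m}x^{m-r}y^r\kappa_j.
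\end{equation*}

We claim that
\begin{equation}\label{eq:relation}
	y^rM^{m-r}\kappa_j=0\qquad\text{for }0\leq r\leq m.
\end{equation}
If $j=0$, this holds because $m=d>\dim B'$.
If $j>0$, then by \eqref{eq:eta} it suffices to show that $L^mu$ restricts to zero on $B$ for each $u\in P^j$.
This restriction has degree $d+m\geq d$, and its image under the Gysin map is $L^{m+1}u=0$.
So \eqref{eq:relation} follows from weak Lefschetz.

In particular, the terms of $[Z]$ with $r=m$ vanish.
For $r<m$ we have the identity
\begin{equation*}
	(ax+M)\sum_{s=0}^{m-1-r}\frac{(-1)^s}{a^{s+1}}x^{m-1-r-s}M^s=x^{m-r}-(-M/a)^{m-r}.
\end{equation*}
Multiplying by $y^r\kappa_j$ and using \eqref{eq:relation}, we see that $t\alpha=[Z]$ for
\begin{equation*}
	\alpha=\sum_{j=0}^{d-1}\ \sum_{\substack{r,s\geq 0\\ r+s\leq m-1}}\frac{(-1)^s}{a^{s+1}}\,x^{m-1-r-s}y^rM^s\kappa_j.
\end{equation*}

On $Z\cong B'$, both $x$ and $y$ restrict to $\beta^*L$, and $\kappa_j$ restricts to $\beta^*\Delta^*\kappa_j$.
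If $s<e$, the class $L^{m-1-s}\Delta^*\kappa_j$ has positive degree.
In this case \eqref{eq:eta} and \eqref{eq:diagonal} give
\begin{equation*}
	\int_Zx^{m-1-r-s}y^rM^s\kappa_j=b^s\int_YL^m\Delta^*\kappa_j=(-1)^jb^s\,\hpr{j}(Y).
\end{equation*}
The only term with $s=e$ has $j=r=0$.
As $\kappa_0=1/v$, its integral is $b^e-\sigma/v$.
For each $j$ and $s$ there are $m-s$ values of $r$, and $(-1)^{e+j}=(-1)^{m-1}$.
Hence
\begin{equation}\label{eq:global}
	(-1)^e\int_Z\alpha=\sum_{j=0}^{d-1}\hpr{j}(Y)\,\Gamma_{d-j}(a,b)-\frac{\sigma}{a^dv}.
\end{equation}

The normal bundle of $Z$ is $N=\beta^*T_Y$, and $t|_Z=(a+b)\beta^*L-\eta$.
Using \eqref{eq:eta} again, we find that
\begin{equation}\label{eq:local}
	(-1)^e\int_Z\sum_{r=0}^e(-t)^rc_{e-r}(N)
	=\sum_{r=0}^e\int_{Z}t^r\,\beta^*c_{e-r}(\Omega^1_Y)
	=\mathrm{C}_Y(a+b)-\sigma.
\end{equation}
By Lemma \ref{lem:nonvanishing}, the numbers \eqref{eq:global} and \eqref{eq:local} are different.
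\end{proof}

\subsection{Determining the sign}\label{subsec:sign}

\begin{recollection}[Hilbert--Waring theorem {\cite{Hilbert}}]\label{rec:waring}
There is an integer $w$, depending only on $e$, such that every positive integer is a sum of at most $w$ positive $e$-th powers.
Writing a fraction $r/s$ as $rs^{e-1}/s^e$, we see that every positive rational number $\sigma$ has the form $\varepsilon_1^e+\cdots+\varepsilon_n^e$ with $n\leq w$ and each $\varepsilon_i$ a positive rational number.
Note that then $\sum_i\varepsilon_i\leq w\sigma^{1/e}$.
\end{recollection}

\begin{theorem}[diagonal inequality]\label{thm:inequality}
Let $a$ and $b$ be positive rational numbers such that $aL_1+bL_2-E$ is ample on $\Bl_\Delta(Y\times Y)$.
Then
\begin{equation*}
	\sum_{j=0}^{d-1}\hpr{j}(Y)\,\Gamma_{d-j}(a,b)<\mathrm{C}_Y(a+b).
\end{equation*}
\end{theorem}

\begin{proof}
The fibers of the second projection $\Bl_\Delta(Y\times Y)\to Y$ are the blow-ups of $Y$ at a point.
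Taking the top self-intersection of our ample class on a fiber shows that $a^dv>1$, where $v=\int_YL^d$.
Choose a rational number $\delta>0$ such that $aL_1+(b-\delta)L_2-E$ is still ample, and an integer $c>0$ such that $cL$ is very ample.

Suppose that $\Phi(a,b)\leq 0$.
Each $\Gamma_m$ is homogeneous of degree $-1$, and $\mathrm{C}_Y$ has degree $e\geq 1$ and leading coefficient $v>0$.
So $\Phi(sa,sb)$ tends to $+\infty$ with $s$, and it has a largest real zero $s_0\geq 1$.
For rational $s>s_0$, the number
\begin{equation*}
	\sigma=\Phi(sa,sb)\Bigl(1-\frac{1}{(sa)^dv}\Bigr)^{-1}
\end{equation*}
is positive and rational, and it tends to $0$ as $s$ tends to $s_0$.
Fix $s$ with $cw\sigma^{1/e}<\delta$, and write $\sigma=\sum_i\varepsilon_i^e$ as in Recollection \ref{rec:waring}.
Then $c\sum_i\varepsilon_i<\delta$.

Now apply Notation \ref{ntn:graph} to the numbers $sa,sb,\varepsilon_1,\ldots,\varepsilon_n$.
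By the choice of $\sigma$, we obtain a contradiction with Proposition \ref{prop:forbidden} once we show that $\pi^*t-E$ is ample.

The blow-up of a section of a smooth morphism commutes with arbitrary basechange.
Hence there is a morphism
\begin{equation*}
	h\colon\Bl_Z(W)\to\Bl_\Delta(Y\times Y)
\end{equation*}
that is the basechange of $\beta$ along the second projection, and $h^*E=E$.
Consider the class
\begin{equation*}
	D=\sum_i\varepsilon_i\,(c\,\beta^*L-F_i)
\end{equation*}
on $B'$.
It is nef, because each $c\,\beta^*L-F_i$ is globally generated.
It is $\beta$-ample, because any positive-dimensional fiber of $\beta$ is one of the projective spaces $F_i$, on which $D$ has degree $\varepsilon_i$.
So the pullback of $D$ to $\Bl_Z(W)$ is nef and $h$-ample.
Finally,
\begin{equation*}
	\pi^*t-E=h^*\Bigl(saL_1+\bigl(sb-c\textstyle\sum_i\varepsilon_i\bigr)L_2-E\Bigr)+D.
\end{equation*}
The class in parentheses is the sum of $aL_1+(b-\delta)L_2-E$ and a nef class, so it is ample.
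Thus $\pi^*t-E$ is ample by Recollection \ref{rec:ample}.
\end{proof}

\begin{corollary}\label{cor:bound}
In the setting of Theorem \ref{thm:inequality}, assume that $b\geq 4a$.
Then for $0\leq j<d$ we have
\begin{equation*}
	\hpr{j}(Y)<2a\,(a/b)^{d-j-1}\,\mathrm{C}_Y(a+b).
\end{equation*}
\end{corollary}

\begin{proof}
The terms of the alternating sum $\sum_{r=0}^{m-1}(r+1)(-a/b)^r$ decrease in absolute value, so the sum is at least $1-2a/b\geq 1/2$.
Hence $\Gamma_m(a,b)\geq b^{m-1}/(2a^m)>0$ for all $m\geq 1$.
Now discard all but one term on the left-hand side of Theorem \ref{thm:inequality}.
\end{proof}

\begin{example}
Let $Y=\PP^2$ and let $L$ be the class of a line.
Then $aL_1+bL_2-E$ is ample for $a,b>1$, and
\begin{equation*}
	\Phi(a,b)=a+b-3-\frac{b}{a^2}+\frac2a=\frac{(a-1)(a^2-2a+ab+b)}{a^2}.
\end{equation*}
So Theorem \ref{thm:inequality} becomes an equality as $a$ tends to $1$.
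\end{example}

\section{Ample classes in towers of covers}\label{sec:ample}

We now produce the classes to which we apply the diagonal inequality (Corollary \ref{cor:ample}).
In \S\ref{subsec:generation} we find a single line bundle that separates the sheets of every cover.
We use it in \S\ref{subsec:contact} to show that maps from a curve to a large cover are homotopic if they agree at many points.
Ampleness follows in \S\ref{subsec:ampleness}.

The closest earlier result is due to Di Cerbo--Di Cerbo \cite{DD}.
They showed that on a complex projective manifold with large algebraic fundamental group, Seshadri constants of points become arbitrarily large on covers.
That concerns the restriction of $aL_1+bL_2-E$ to the fibers of the second projection, whereas we also need to control $b$.
Divisors on a self-product with very unequal weights on the two factors go back to Vojta \cite{Vojta}.

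\subsection{Uniform global generation}\label{subsec:generation}

The following is a variant of Fujita's vanishing theorem, and we use his Frobenius argument \cite{Fujita}.

\begin{lemma}\label{lem:generation}
Let $S$ be a smooth projective variety with a very ample line bundle $A$.
There is an integer $\mu>0$ such that for every finite étale morphism $\nu\colon S'\to S$, the sheaf $\nu_*\Ocal_{S'}\otimes A^{\mu}$ is globally generated.
\end{lemma}

\begin{proof}
Let $\Ecal$ range over the vector bundles $\nu_*\Ocal_{S'}$.
By Castelnuovo--Mumford regularity \cite[Lecture 14]{Mumford}, it is enough to prove the following for each $j\geq 1$.
\begin{itemize}
	\item[$(\ast_j)$] For every coherent sheaf $\Fcal$ there is an $n_0$ such that $\Hup^j(S;\Fcal\otimes\Ecal\otimes A^n)=0$ for all $n\geq n_0$ and all $\Ecal$.
\end{itemize}
This is clear for $j>\dim S$.
Assume $(\ast_{j+1})$.
Every $\Fcal$ is a quotient of a finite sum of sheaves $\omega_S\otimes A^{-r}$.
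Applying $(\ast_{j+1})$ to the kernel reduces $(\ast_j)$ to the case $\Fcal=\omega_S$.
In characteristic $0$, this case is Kodaira vanishing on $S'$.

In characteristic $p>0$, write $\Fr$ for the absolute Frobenius of $S$.
Since $\nu$ is étale, $\Fr^*\Ecal\cong\Ecal$.
Apply $(\ast_{j+1})$ to the kernel of the surjective Cartier operator $\Fr_*\omega_S\to\omega_S$.
By the projection formula, we obtain an $n_0\geq 1$ such that for all $n\geq n_0$ and all $\Ecal$ there is a surjection
\begin{equation*}
	\Hup^j(S;\omega_S\otimes\Ecal\otimes A^{pn})\to\Hup^j(S;\omega_S\otimes\Ecal\otimes A^{n}).
\end{equation*}
Iterating, the target is a quotient of $\Hup^j(S;\omega_S\otimes\Ecal\otimes A^{p^rn})$ for every $r$.
For each fixed $\Ecal$, this group is zero for $r\gg 0$ by Serre vanishing.
\end{proof}

\subsection{Maps with large contact are homotopic}\label{subsec:contact}

For the rest of this section, $X$ is a smooth projective variety of positive dimension and $L$ is a very ample line bundle on $X$.

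\begin{notation}
Let $Y\to X$ be a cover and $C$ a curve.
For a morphism $f\colon C\to Y$, write $\deg f=\deg f^*L$, and write $\bar f\colon C\to X$ for the composite with the covering map.
Given distinct morphisms $f,g\colon C\to Y$, their \emph{contact} $\iota(f,g)$ is the degree of the effective divisor $(f,g)^{-1}(\Delta)$ on $C$.
\end{notation}

\begin{lemma}\label{lem:liouville}
For all distinct $f,g\colon C\to Y$, we have $\iota(f,g)\leq\deg f+\deg g$.
\end{lemma}

\begin{proof}
If $\bar f=\bar g$, then $f$ and $g$ are distinct lifts of one morphism along a finite étale morphism.
As $C$ is connected, they agree nowhere.
If $\bar f\neq\bar g$, there are sections $u,u'$ of $L$ on $X$ such that $\bar f^*u\otimes\bar g^*u'-\bar f^*u'\otimes\bar g^*u$ is nonzero.
This section of $f^*L\otimes g^*L$ vanishes on $(f,g)^{-1}(\Delta)$.
\end{proof}

The next proposition requires no hypothesis on the homotopy type of $X$.

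\begin{proposition}\label{prop:contact}
For every $a>0$, there is a cover $Y_0\to X$ with the following property.
Let $Y\to Y_0$ be a cover, and let $f,g\colon C\to Y$ be distinct morphisms from a curve such that
\begin{equation*}
	\iota(f,g)>a(\deg f+\deg g).
\end{equation*}
Then $\bar f$ and $\bar g$ are homotopic.
\end{proposition}

\begin{proof}
Fix a base point of $X$, and let $U$ range over the cofiltered system of pointed Galois covers of $X$.
If $U$ has group $G$, set
\begin{equation*}
	S_U=(U\times U)/G,
\end{equation*}
where $G$ acts diagonally.
This scheme is finite étale over $X\times X$, and it represents the isomorphisms between the two pullbacks of the $G$-torsor $U$.
So two morphisms $C\to X$ are homotopic precisely when the resulting morphism $C\to X\times X$ lifts to every $S_U$.
The diagonals of the $U$ define compatible closed immersions $X\to S_U$ lifting the diagonal of $X$.

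\emph{Step 1: base loci.}
By Lemma \ref{lem:generation}, there is a line bundle $A=(L\boxtimes L)^{\mu}$ on $X\times X$ such that, for every $U$, the space
\begin{equation*}
	R_U=\Hup^0(S_U;A)
\end{equation*}
separates the $k$-points in each fiber of $S_U\to X\times X$.
Fix an integer $\lambda\geq\mu/a$.
Let $D\subset X\times X$ and $D_U\subset S_U$ be the subschemes defined by the $\lambda$-th power of the ideal of $X$.
Since $S_U\to X\times X$ is étale, it maps $D_U$ isomorphically to $D$.
We therefore have compatible restriction maps
\begin{equation*}
	R_U\to\Hup^0(D;A).
\end{equation*}
Write $I_U$ for the kernel, and $Z_U\subset S_U$ for the common zero locus of $I_U$ with its reduced structure.
If $U'$ dominates $U$, then $R_U\subset R_{U'}$ and $I_U\subset I_{U'}$, so $Z_{U'}$ maps to $Z_U$.

\emph{Step 2: the base loci stabilize.}
The vector space $\Hup^0(D;A)$ is finite-dimensional.
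Choose $U_1$ for which the image of $R_{U_1}$ in it is maximal.
Then for every $U$ dominating $U_1$,
\begin{equation}\label{eq:split}
	R_U=R_{U_1}+I_U.
\end{equation}
We claim that $Z_U\to Z_{U_1}$ is a closed immersion.
It is finite and unramified, so it suffices to check that it is injective on $k$-points.
Suppose that distinct points $z,z'\in Z_U(k)$ have the same image.
They lie in the same fiber over $X\times X$, so some $u\in R_U$ vanishes at $z$ but not at $z'$.
Use \eqref{eq:split} to write $u=u_1+u_2$ with $u_1\in R_{U_1}$ and $u_2\in I_U$.
Then $u_1$ takes the same value at $z$ and $z'$, and $u_2$ vanishes at both.
This contradiction proves the claim.

The images of the $Z_U$ in the noetherian scheme $Z_{U_1}$ form a cofiltered family of closed subsets.
Choose a pointed Galois cover $Y_0$ dominating $U_1$ for which this image is minimal.
For every $U$ dominating $Y_0$, the morphism $Z_U\to Z_{Y_0}$ is a surjective closed immersion with reduced target, hence an isomorphism.
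Consequently, every morphism to $Z_{Y_0}$ lifts to $S_U$ for all such $U$.

\emph{Step 3: conclusion.}
Let $f$ and $g$ be as in the statement, and consider the composite
\begin{equation*}
	\varphi\colon C\xrightarrow{(f,g)}Y\times Y\longrightarrow Y_0\times Y_0\longrightarrow S_{Y_0}.
\end{equation*}
It maps the divisor $F=(f,g)^{-1}(\Delta)$ into the subscheme $X\subset S_{Y_0}$.
So for each $u\in I_{Y_0}$, the section $\varphi^*u$ vanishes on $\lambda F$.
Since
\begin{equation*}
	\deg(\lambda F)>\lambda a(\deg f+\deg g)\geq\mu(\deg f+\deg g)=\deg\varphi^*A,
\end{equation*}
we have $\varphi^*u=0$.
Thus $\varphi$ factors through $Z_{Y_0}$.
By Step 2, the morphism $(\bar f,\bar g)\colon C\to X\times X$ lifts to $S_U$ for every $U$ dominating $Y_0$, and hence for every $U$.
\end{proof}

\subsection{Ampleness}\label{subsec:ampleness}

\begin{corollary}\label{cor:ample}
Assume that $L$ is virtually divisible, and let $a>0$ be rational.
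There is a cover $Y_0\to X$ such that for every cover $Y\to Y_0$, the class $aL_1+3L_2-E$ is ample on $\Bl_\Delta(Y\times Y)$.
\end{corollary}

\begin{proof}
Choose a rational number $a'$ with $0<a'<\min(a,2)$, and let $Y_0$ be the cover that Proposition \ref{prop:contact} provides for $a'$.
We first show that
\begin{equation*}
	\theta=a'L_1+2L_2-E
\end{equation*}
is nef.
The divisor $E$ is the bundle of lines in $T_Y$, and $\theta|_E=(a'+2)L+\Ocal_E(1)$.
Embed $X$ in a projective space $\PP$ using $L$.
The bundle $\Omega^1_Y\otimes L^2$ is a quotient of the pullback of $\Omega^1_{\PP}(2)$, so it is globally generated.
Hence $\theta|_E$ is nef.

The normalization $C$ of a one-dimensional subvariety not contained in $E$ comes with distinct morphisms $f,g\colon C\to Y$, and
\begin{equation*}
	\theta\cdot C=a'\deg f+2\deg g-\iota(f,g).
\end{equation*}
If $\iota(f,g)\leq a'(\deg f+\deg g)$, this number is nonnegative.
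Otherwise $\bar f$ and $\bar g$ are homotopic, so $\deg f=\deg g$ by Lemma \ref{lem:degree}.
Lemma \ref{lem:liouville} then gives $\iota(f,g)\leq 2\deg g$, and again $\theta\cdot C\geq 0$.
So $\theta$ is nef.

For $r\gg 0$, the class $\theta'=rL_1+rL_2-E$ is ample.
For small rational $\tau>0$, the class $aL_1+3L_2-E$ is the sum of the ample class $(1-\tau)\theta+\tau\theta'$ and a nonnegative combination of $L_1$ and $L_2$.
Hence it is ample.
\end{proof}

\section{Application: the Hopf and Singer conjectures}\label{sec:application}

It remains to put Corollaries \ref{cor:bound} and \ref{cor:ample} together.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety of dimension $d$ that carries a virtually divisible ample line bundle.
Then:
\begin{enumerate}
	\item For every $\varepsilon>0$, there is a cover $Y_0\to X$ such that for every cover $Y\to Y_0$ and every $i\neq d$, we have $h^i(Y)\leq\varepsilon\deg(Y/X)$.
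	\item The ratios $h^d(Y)/\deg(Y/X)$ converge to $(-1)^d\chi(X)$ along the covers of $X$.
	\item We have $(-1)^d\chi(X)\geq 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L$ be a virtually divisible ample line bundle.
Replacing $L$ by a power, we may assume that it is very ample.

We begin with (1), which is vacuous for $d=0$.
If $d=1$, we only need covers of arbitrarily large degree.
These exist, because if $L$ has an $n$-th root on $Y$, then $n$ divides $\deg(Y/X)\deg L$.

Let $d\geq 2$, and let $c$ be the maximum of $|\mathrm{C}_X|$ on the interval $[3,4]$.
Choose a rational number $0<a\leq 3/4$ with $2dca\leq\varepsilon$, and let $Y_0$ be as in Corollary \ref{cor:ample}.
Let $Y\to Y_0$ be a cover.
The preimage of a smooth hyperplane section of $X$ is a smooth ample divisor of class $L$ on $Y$.
Since $\Omega^1_Y$ is the pullback of $\Omega^1_X$, we have $\mathrm{C}_Y=\deg(Y/X)\,\mathrm{C}_X$.
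So Corollary \ref{cor:bound} with $b=3$ shows that
\begin{equation*}
	\hpr{j}(Y)\leq 2ca\deg(Y/X)\qquad\text{for }0\leq j<d.
\end{equation*}
For $i<d$, it follows that
\begin{equation*}
	h^i(Y)=\hpr{i}(Y)+\hpr{i-2}(Y)+\cdots\leq\varepsilon\deg(Y/X).
\end{equation*}
Poincaré duality gives the same bound for $i>d$.

By Observation \ref{obs:diagonal}, we have $\chi(Y)=\deg(Y/X)\,\chi(X)$ for every cover $Y$.
Thus (1) implies (2), and (2) implies (3).
\end{proof}

\begin{corollary}[Hopf and Singer conjectures]\label{cor:aspherical}
The conclusions of Theorem \ref{thm:main} hold for every smooth variety that admits a finite morphism to a projective étale $\Kpi$, or to a projective abelian scheme over one.
In particular, every smooth closed subvariety $Z$ of such a variety satisfies $(-1)^{\dim Z}\chi(Z)\geq 0$.
\end{corollary}

\begin{proof}
By Example \ref{ex:divisible}, all of these carry a virtually divisible ample line bundle.
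\end{proof}

\begin{remark}[limits of the method]
The cover $Y_0$ comes from a noetherianity argument, so we obtain no rate of convergence.
We also do not treat varieties that only have large fundamental group.
For these, homotopic curves need not have the same degree, and we lose the bound on $b$ in Corollary \ref{cor:ample}.
Finally, the conjecture of \cite{LMW,AW} on Euler characteristics of arbitrary perverse sheaves has an analogue in characteristic $p$, which we do not address.
\end{remark}

\end{document}
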